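\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=2.8cm]{geometry}
\newcommand{\cO}{\mathcal O}\newcommand{\cR}{\mathcal R}\newcommand{\cW}{\mathcal W}
\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}\newcommand{\cP}{\mathcal P}\newcommand{\cK}{\mathcal K}
\newcommand{\bG}{\mathbf G}\newcommand{\bH}{\mathbf H}\newcommand{\bL}{\mathbf L}
\newcommand{\bP}{\mathbf P}\newcommand{\bU}{\mathbf U}\newcommand{\bV}{\mathbf V}
\newcommand{\bB}{\mathbf B}\newcommand{\fS}{\mathfrak S}\newcommand{\Za}{\mathbb Z/p^a}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\GU}{GU}\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}\DeclareMathOperator{\PSU}{PSU}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\res}{res}
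\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{notn}[thm]{Notation}

\begin{document}
\title[Principal blocks with a given fusion system]{On the derived equivalence class of principal blocks with a given fusion system}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Principal blocks, fusion systems, derived equivalences, Deligne--Lusztig varieties}
\subjclass[2020]{Primary 20C20, 20C33, 20D20}

\begin{abstract}
Let $p>13$ be a prime. We prove that finite groups with isomorphic $p$-fusion systems have derived equivalent principal $p$-blocks, provided that they have no composition factor $\PSU_3(p^f)$, and no composition factor $\PSL_2(p^f)$ with $f\ge2$. There is no restriction on the Sylow $p$-subgroups. The first exception is necessary. The proof uses the classification of the finite simple groups.
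\end{abstract}
\maketitle

\section{Introduction}

Let $p$ be a prime, and let $\cO$ be the ring of integers in a sufficiently large finite extension $K$ of $\mathbb Q_p$, with residue field $k$. We write $B_0(G)$ for the principal block of $\cO G$. This article studies how much of $B_0(G)$ is determined by the $p$-fusion system of the finite group $G$. Recurring notation is listed in Section~\ref{glossary}.

Call $G$ \emph{admissible} if no component of $G/O_{p'}(G)$ is isomorphic to $\PSU_3(p^f)$ with $f\ge1$, or to $\PSL_2(p^f)$ with $f\ge2$. Our main result is the following.

\begin{thm}\label{main}
Let $p>13$, and let $G$ and $G'$ be admissible finite groups with isomorphic $p$-fusion systems. Then $B_0(G)$ and $B_0(G')$ are derived equivalent.
\end{thm}

The theorem is deduced in Section~\ref{synthesis} from Propositions~\ref{linked} and~\ref{glue}. The usual derived invariants give the following consequence.

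\begin{cor}
Let $p>13$. The $p$-fusion system of an admissible group $G$ determines the centre and the Hochschild cohomology of $B_0(G)$, its perfect isometry class, its number of irreducible characters of each height, and its Cartan matrix up to integral congruence. \qed
\end{cor}

Hiss and Lassueur \cite{HL26} determine the endo-permutation invariants of the cyclic blocks of special linear and unitary groups, as part of the programme of classifying blocks up to categorical equivalence. For cyclic blocks this refines Rickard's theorem \cite{Ri89} that the fusion system determines the derived category. Theorem~\ref{main} extends Rickard's theorem, for principal blocks, to arbitrary defect groups.

Brou\'e \cite{Br90} conjectured such an extension for abelian defect groups, and Rouquier \cite{Ro01} for abelian hyperfocal subgroups. For principal blocks of admissible groups and $p>13$, both conjectures follow by taking for $G'$ the normalizer of the subgroup in question. In Theorem~\ref{main}, however, fusion need not be controlled by any local subgroup, and neither group need embed in the other.

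The closest earlier result is that of Chuang and Rouquier \cite{CR08} on blocks of equal weight of symmetric groups, and of general linear groups over a fixed field. Classical groups at linear primes are treated in \cite{DVV}, and Livesey \cite{Li14} constructs perfect isometries between blocks of linear and unitary groups. Coincidences between fusion systems of groups of Lie type were found by Broto, M\o ller and Oliver \cite{BMO12}.

The proof replaces the components of $G$ by those of $G'$, compatibly with all automorphisms, including those of order $p$. Section~\ref{analysis} provides the required equivalences in three steps.

First we prove a Mackey formula in the derived category for the Deligne--Lusztig varieties attached to roots of the full twist \cite{BMi97,DM14}. Disjointness of the cohomology of such varieties is the subject of recent work of Eteve \cite{Et26}. The Mackey formula for characters was completed by Cotner \cite{Co26}, and hyperbolic localization is also applied to Deligne--Lusztig theory in \cite{GRV}. We do not use these three preprints.

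Next we compare linear and unitary groups over different fields. This combines the braided category of Joyal and Street \cite{JS95}, a reconstruction argument in the manner of Kazhdan and Wenzl \cite{KW93}, and Drinfeld's twisting of braided categories \cite{Dr91}.

Finally we prove a uniqueness theorem for the resulting endomorphism algebras, extending an idea of Puig \cite{Pu90}. The passage to arbitrary groups in Section~\ref{synthesis} builds on the Clifford theory of Marcus \cite{Ma96}.

\begin{rem}
(a) The groups $G=\PSU_3(q)$, $q=p^f$, have to be excluded; compare \cite{Rob00}. The normalizer $G'$ of a Sylow $p$-subgroup $D$ controls fusion. In either principal block let $z$ be the sum of the central idempotents of the characters of positive height. A derived equivalence would induce an isomorphism of centres preserving $z$. For $G'$ we have $z=1-q^{-1}\sum_{u\in Z(D)}u$, so $qz$ is integral. For $G$, one of these characters has degree $q(q-1)$ and the others have degree $q(q^2-q+1)$. At a regular element of order dividing $q^2-q+1$ the first takes the value $-1$ and the others vanish. Hence $qz$ is not integral.

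(b) We exclude $\PSL_2(p^f)$ only because we lack an equivalence with the Borel subgroup that is compatible with all field automorphisms. The bound $p>13$ makes the Sylow $p$-subgroups of sporadic groups cyclic. We do not prove that our equivalences are splendid.
\end{rem}

\section{Preliminaries}

We enlarge $K$ finitely many times without comment. For a $p'$-group $U$ put $e_U=|U|^{-1}\sum_{u\in U}u$.

\begin{lem}\label{AD}
Let $f\colon G\to\tilde G$ be a homomorphism which is the identity on a common normal subgroup $N$ of $p'$-index. Let $D$ be a Sylow $p$-subgroup of $N$. If $\tilde G=f(G)C_{\tilde G}(D)$, then $f$ induces an isomorphism $B_0(G)\cong B_0(\tilde G)$.
\end{lem}
\begin{proof}
By the theorem of Alperin and Dade \cite{Al76,Da77}, the principal blocks of $N$, $NC_G(D)$ and $NC_{\tilde G}(D)$ are naturally isomorphic. Both $B_0(G)$ and $B_0(\tilde G)$ are crossed products of this algebra with $G/NC_G(D)$.
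\end{proof}

Call a perfect complex $T$ of $\cO G$-modules \emph{rigid} if $\RHom(T,T)$ is concentrated in degree $0$ and $\cO$-free. Put $E=\End(T)^{\rm op}$. Then $T$ lifts to a complex of $(\cO G,E)$-bimodules, uniquely up to quasi-isomorphism \cite{Ke00}. A lift is $T\otimes^{\mathbb L}_{\mathcal E}E$, where $\mathcal E$ is the truncation in degrees $\le0$ of the differential graded endomorphism algebra. If $Z$ is a central $p$-subgroup of $G$, we may compute this by the bar construction over $\cO Z$. The result inherits gradings and group actions from $T$, and its two $Z$-actions coincide.

\begin{lem}\label{generate}
If $T$ is rigid, then $E$ is symmetric. If in addition $T$ is perfect over $E$, then $T$ is a tilting complex for a sum of blocks of $\cO G$.
\end{lem}
\begin{proof}
For perfect $X,Y$, the form $|G|^{-1}\Tr$ makes $\RHom(X,Y)$ dual to $\RHom(Y,X)$; here $\Tr$ is the alternating trace. Thus $E$ is symmetric. If $T$ is perfect over $E$, so is its dual $T^*$. In the triangle $T\otimes_E^{\mathbb L}T^*\to\cO G\to C$, the first term then lies in the thick subcategory generated by $T$, and $\RHom(T,C)=0$. By duality $\RHom(C,T)=0$. So the triangle splits $\cO G$ into two summands with no homomorphisms between them.
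\end{proof}

\begin{lem}\label{perfect}
Let $H=\GL_n(q)$ with $p\mid q-1$, and let $X\in D^b(\cO H)$. Suppose that $e_UX$ is perfect over $O_p(Z(L))$ for every standard parabolic subgroup $LU$. Then $X$ is perfect.
\end{lem}
\begin{proof}
Otherwise, by Chouinard's theorem, there is a minimal elementary abelian $p$-subgroup $A$ over which $X$ is not perfect. It is diagonalizable, so we may assume that $C_H(A)=L$ is standard. As $C_U(A)=1$, the group $A$ fixes no non-trivial irreducible character of $U$. So $(1-e_U)X$ is a sum of complexes induced from summands of restrictions of $X$ to proper subgroups of $A$. It is therefore perfect over $A$, and so is $e_UX$, a contradiction.
\end{proof}

We use three standard facts from Clifford theory. Let $\Delta\le G\times G'$ project onto both factors. Put $G_1=\Delta\cap G$ and $G_1'=\Delta\cap G'$, so that $G/G_1=G'/G_1'$.

\begin{itemize}
\item[(E1)] If a two-sided tilting complex for $B_0(G_1)$ and $B_0(G_1')$ extends to $\Delta$, then the sums of the blocks of $G$ and $G'$ covering these two blocks are derived equivalent. Such a $\Delta$-complex exists if the two sums have $G/G_1$-graded tilting complexes with isomorphic graded endomorphism algebras \cite{Ma96,Ma03}.
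\item[(E2)] If the two actions of a common central $p$-subgroup $Z$ on a two-sided tilting complex $X$ coincide, then $\cO\otimes^{\mathbb L}_{\cO Z}X$ is a two-sided tilting complex for the quotients by $Z$. This is base change along $\cO Z\to\cO$.
\item[(E3)] A complex with local endomorphism ring over a normal subgroup with cyclic $p'$-quotient extends to the whole group if it is stable.
\end{itemize}

\section{Analysis}\label{analysis}

From now on $p>13$.

\subsection{The varieties}

\begin{notn}\label{setup}
(i) Let $\bG$ be a connected reductive group in characteristic $r\ne p$, with a Steinberg endomorphism $F$. Groups of $F$-fixed points are denoted by light letters. On the real cocharacter spaces of the maximal tori fix a conjugation invariant scalar product for which $F$ is $q$ times an isometry. A real cocharacter $\mu$ defines a parabolic subgroup $\bP(\mu)=\bL(\mu)\bU(\mu)$.

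(ii) Fix a positive $\alpha\in2\pi\mathbb Q$. An \emph{eigenvector} is a complex cocharacter $v$ of an $F$-stable torus with $Fv=qe^{i\alpha}v$. Let $\bL=\bL_v$ be its centralizer, and put $\bP_\theta=\bP(\operatorname{Re}e^{i\theta}v)$. Then $F(\bP_\theta)=\bP_{\theta+\alpha}$. Outside a discrete set of angles, called \emph{walls}, $\bP_\theta=\bL\bU_\theta$ has Levi complement $\bL$.

(iii) Choose non-walls $\theta_0<\dots<\theta_s=\theta_0+\alpha$ with gaps at most $\pi$, and write $\bP_j=\bL\bU_j$ for $\bP_{\theta_j}$. On $\hat\bG=\bG^s$ put $\hat F(g_0,\dots,g_{s-1})=(g_1,\dots,g_s)$, where $g_s=F(g_0)$. Let $\hat\bP=\hat\bL\hat\bU=\bP_0\times\dots\times\bP_{s-1}$, and set
$$Y_v=\{g\hat\bU\mid g^{-1}\hat F(g)\in\hat\bU\hat F(\hat\bU)\},\qquad X_v=Y_v/L\subseteq\hat\bG/\hat\bP .$$
These are Deligne--Lusztig varieties of $(\hat\bG,\hat F)$, of dimension $d_v=\frac{\alpha}{2\pi}(\dim\bG-\dim\bL)$. The complex $R\Gamma_c(Y_v,\cO)$ is perfect over $G$ and over $L$. It defines a functor $\cR_v\colon D^b(\cO L)\to D^b(\cO G)$ with a two-sided adjoint ${}^*\cR_v$; see \cite{BR03}. A superscript indicates an ambient group other than $\bG$.

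(iv) To treat field automorphisms of $p$-power order $\kappa$, we take $\bG=\bG_1^\kappa$ and $F(g_1,\dots,g_\kappa)=(F_1g_\kappa,F_1g_1,\dots,F_1g_{\kappa-1})$. Then $G=\bG_1^{F_1^\kappa}$, and the group $R$ of cyclic permutations of the factors induces these automorphisms. Eigenvectors of $(\bG_1,F_1)$ are embedded diagonally, and so are fixed by $R$.
\end{notn}

We regard varieties up to universal homeomorphism.

\begin{lem}\label{paths}
{\rm (a)} The variety $Y_v$ is canonically independent of the $\theta_j$.

{\rm (b)} A path from $v$ to $v'$ of eigenvectors with centralizer $\bL$ gives a $G\times L$-isomorphism $Y_v\cong Y_{v'}$, which depends only on the homotopy class of the path.

{\rm (c)} If $u$ is an eigenvector of $\bL_v$ and $\eta>0$ is small, then $Y_v\times_LY_u^{\bL}\cong Y_{v+\eta u}$. These isomorphisms are associative and compatible with {\rm (b)}.
\end{lem}
\begin{proof}
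Extend the $\theta_j$ periodically, and put $g_{j+s}=F(g_j)$. A point of $Y_v$ is then a sequence of cosets $g_j\bU_j$ in which neighbours meet. If $\theta<\theta'<\theta''\le\theta+\pi$ are non-walls, then
$$\bU_\theta\cap\bU_{\theta''}\le\bU_{\theta'}=(\bU_{\theta'}\cap\bU_\theta)(\bU_{\theta'}\cap\bU_{\theta''}).$$
Hence forgetting the coset at $\theta'$ is an isomorphism. Common refinements give (a). A choice of angles for $v$ also serves for nearby vectors with the same centralizer, and gives the same groups $\bU_j$. Thus the $Y_v$ form a local system, which is (b). For common angles the map in (c) is $((g_j),(l_j))\mapsto(g_jl_j)$, the usual transitivity isomorphism. The compatibilities are evident from this formula.
\end{proof}

\subsection{The Mackey filtration}

\begin{thm}\label{mackey}
Let $v,v'$ be eigenvectors with centralizers $\bL,\bL'$. Let $\mathcal S$ be the set of $x\in\bG$ such that $\bL\cap{}^x\bL'$ contains a maximal torus. Then the bimodule complex of ${}^*\cR_{v'}\cR_v$ has a finite filtration with layers
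$$\operatorname{ad}(x^{-1})\circ\cR_v^{{}^x\bL'}\circ{}^*\cR^{\bL}_{{}^xv'},\qquad x\in L\backslash\mathcal S^F/L'.$$
If $R$ fixes $v$, $v'$ and the representatives $x$, this holds $R$-equivariantly.
\end{thm}

\begin{proof}
By Lemma~\ref{paths} we may rotate $v'$ slightly, so that $v$ and $v'$ have no common wall. Choose common angles such that each interval $(\theta_{j-1},\theta_j)$ contains at most one wall, and the last contains none. Say that $j$ is of the \emph{first kind} if the interval contains a wall of $v$; then $\bP'_{j-1}=\bP'_j$. Otherwise $j$ is of the \emph{second kind}, and $\bP_{j-1}=\bP_j$. A superscript minus denotes the opposite group.

The cell $\bP_{j-1}\bP_j\cong\bU_{j-1}\times\bL\times(\bU_j\cap\bU_{j-1}^-)$ is the non-vanishing locus, in its closure, of a highest weight matrix coefficient. This function is invariant under conjugation by $\bL$. Taking limits under a cocharacter $\lambda$ of $\bL$ gives the following, and likewise for the primed groups.
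\begin{itemize}
\item[$(*)$] An element of $\bP(\lambda)$ in the closure of the cell lies in the cell if and only if its component in $\bL(\lambda)$ does. In that case its three factors lie in $\bP(\lambda)$.
\end{itemize}

\emph{Step 1: a monotone function.} For $x\in\mathcal S$ put $\omega(x)=\operatorname{Im}\langle v,{}^xv'\rangle$, using the hermitian extension of the scalar product. This depends only on $\bL x\bL'$, and $\omega(F(x))=\omega(x)$. Let $x,y\in\mathcal S$. According to the kind of $j$, suppose that
\begin{equation}\label{meet}
\bP_{j-1}x\bP_j'\cap\bP_jy\bP_j'\ne\emptyset,\qquad\text{respectively}\qquad \bP_j^-x\bP'_{j-1}\cap\bP_j^-y\bP_j'\neq\emptyset .
\end{equation}
We claim that $\omega(x)\le\omega(y)$, with equality only if $\bL x\bL'=\bL y\bL'$.

In the first case write $e^{i\theta}v=\mu+i\nu$ and $e^{i\theta}v'=\mu'+i\nu'$ at the wall $\theta$. Then $\omega(x)=(\nu,{}^x\mu')-(\mu,{}^x\nu')$ and $\bP'_j=\bP(\mu')$. The groups $\bP_{j-1}$ and $\bP_j$ lie in $\bP(\mu)$, and induce on $\bL(\mu)$ the parabolic subgroups of $\nu$ and $-\nu$. We may therefore assume that $yx^{-1}$ represents an element of the Weyl group of $\bL(\mu)$, so that $(\mu,{}^x\nu')=(\mu,{}^y\nu')$.

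Choose a Borel subgroup of $\bL(\mu)$ for which $\nu$ is dominant. For suitable representatives, the Schubert cell of $x$ meets the opposite cell of $y$, so $y\le x$ in the Bruhat order. Thus ${}^y\mu'$ arises from ${}^x\mu'$ by successive reflections, each adding a positive multiple of a positive coroot. Each of them strictly increases the scalar product with $\nu$, unless it belongs to $\bL$. This proves the claim in the first case. The second case is the first for $(v',-v,x^{-1},y^{-1})$, and this substitution preserves $\omega$.

\emph{Step 2: the filtration.} The complex to be filtered is $R\Gamma(Y_{v'})[2d_{v'}]\otimes_G^{\mathbb L}R\Gamma_c(Y_v)$. Let $\cG$ be the derived direct image of the constant sheaf under $Y_{v'}\to\cP=\hat\bG/\hat\bP'$. As $\cP$ is projective, our complex is $R\Gamma_c([G\backslash(\cP\times Y_v)],\cG)[2d_{v'}]$. The quotient becomes a variety on replacing $Y_v$ by its preimage in $\hat\bG$, which only shifts degrees.

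Stratify by the $\hat\bP$-orbit of $g^{-1}z$, where $(z,g\hat\bU)\in\cP\times Y_v$. The orbits correspond to sequences $\underline x=(x_0,\dots,x_{s-1})$ in $\bL\backslash\mathcal S/\bL'$; put $x_s=F(x_0)$. Each orbit retracts along $\hat\bU$ onto the projective variety $\cP_{\underline x}=\hat\bL\underline x\hat\bP'/\hat\bP'$. Let $\cG_{\underline x}$ be the $!$-direct image of $\cG$ from the stratum to $\cP_{\underline x}$. We obtain a filtration with layers $R\Gamma(\cP_{\underline x},\cG_{\underline x})[2d_{v'}]$.

Call $\underline x$ \emph{constant} if $x_0,\dots,x_s$ lie in one double coset. By Lang's theorem that double coset contains an element of $G$. After conjugating $v'$ we may then take all $x_j=1$.

\emph{Step 3: we have $\cG_{\underline x}=0$ unless $\underline x$ is constant, and in that case $\cG_{\underline x}$ is $*$-extended from $X_{v'}^{\bL}\subseteq\cP_{\underline x}$.} We may check this with coefficients in $k$. By \cite[Theorem A]{BR03}, the perfect complexes of $kL'$-modules are generated by the cohomology complexes of the Deligne--Lusztig varieties of Borel subgroups $\bB$ of $\bL'$. So it suffices to prove the assertion after tensoring $\cG$ over $L'$ with such a complex. By transitivity we may thus replace $\cG$ by $\rho_*\cG''$. Here $\rho\colon\prod_j\bG/\bB_j\to\cP$ is the projection, $\bB_j=\bB\bU_j'$ for $j<s$, $\bB_s=F(\bB_0)$, and $\cG''$ is the $*$-extension of a rank one Kummer local system on the corresponding Deligne--Lusztig variety.

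As $\rho$ is proper, $\cG_{\underline x}$ is now filtered by the $\rho_*\cG''_{\underline y}$, where $y_j\in x_j\bL'$ and $Z(\bL)^\circ\le{}^{y_j}\bB_j$. Kummer systems are multiplicative. Hence, by the K\"unneth formula, the pull-back of $\cG''_{\underline y}$ to $\hat\bL$ is a shift of the pull-back of
$$\res_1\cK_1\boxtimes\dots\boxtimes\res_s\cK_s$$
under the Lang map. Here $\cK_j$ is the $*$-extension to $\bG$ of a Kummer system on $y_{j-1}\bB_{j-1}\bB_jy_j^{-1}$. The functor $\res_j$ is restriction to $\bU_{j-1}\bL\bU_j$ followed by $!$-direct image to $\bL$.

If $j$ is of the first kind, $\cK_j$ is supported on the closed set $x_{j-1}\bP_j'x_j^{-1}$. If $j$ is of the second kind, write $\bP_j=\bP(\lambda)$ with $\lambda$ a cocharacter of $Z(\bL)^\circ$. Then $\cK_j$ is equivariant for conjugation by a multiple of $\lambda$. By Braden's theorem \cite{Bra03,Rz19}, $\res_j\cK_j$ is also the $*$-direct image to $\bL$ of the $!$-restriction of $\cK_j$ to $\bP_j^-$. So it is a $*$-direct image from $\bP_j^-\cap x_{j-1}\bP'_{j-1}\bP_j'x_j^{-1}$.

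In both cases $\res_j\cK_j\ne0$ implies \eqref{meet} for $(x_{j-1},x_j)$. Since $\omega(x_s)=\omega(x_0)$, Step~1 forces $\underline x$ to be constant. If all $x_j=1$, then $(*)$ shows that $\res_j\cK_j$ is $*$-extended from $(\bP'_{j-1}\cap\bL)(\bP_j'\cap\bL)$. This property is preserved by external products, by smooth pull-back and descent, and by $\rho_*$.

\emph{Step 4: the layers.} Let all $x_j=1$, and put $J=L\cap L'$. By $(*)$, the part of the stratum above $X_{v'}^{\bL}$ avoids the boundary of $X_{v'}$. So on $X_{v'}^{\bL}$ the complex $\cG_{\underline x}$ is the $!$-direct image of the constant sheaf on the space $\mathcal Z$ of pairs
$$(gll'^{-1}\hat\bU',\,g\hat\bU)\in[G\backslash(Y_{v'}\times Y_v)],$$
where $l\in\hat\bL$ represents a point of $Y_{v'}^{\bL}$, and $l'\in\hat\bL'$. For fixed $l,l'$, the condition on $h=g^{-1}\hat F(g)\in\hat\bU\hat F(\hat\bU)$ reads
$$l^{-1}h\hat F(l)\in\hat\bU'\,l'^{-1}\hat F(l')\,\hat F(\hat\bU').$$
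By $(*)$, it is solvable exactly if $l'$ represents a point of $Y_v^{\bL'}$. The solutions then form an affine space, with a coordinate for each $j$ and each root of $\bU_{j-1}\cap\bU'_{j-1}$ or of $\bU_j\cap\bU_j'$. The pair determines $g$ up to a conjugate of $\hat\bU\cap\hat\bU'$.

Hence $\mathcal Z\to Y_{v'}^{\bL}\times_JY_v^{\bL'}$ is smooth with acyclic fibres. Their dimension $f$ is the number of times a root enters $\bU_\theta\cap\bU_\theta'$ while $\theta$ increases by $\alpha$. Each root outside $\bL$ and $\bL'$ enters once per full turn, just as it enters $\bU'_\theta$. Therefore $f=d_{v'}-\dim Y_{v'}^{\bL}$. By Step~3 the layer is
$$R\Gamma(Y_{v'}^{\bL})[2\dim Y_{v'}^{\bL}]\otimes_J^{\mathbb L}R\Gamma_c(Y_v^{\bL'}),$$
as asserted. The filtration and the identifications are equivariant for $L$, $L'$ and $R$.
\end{proof}

\subsection{The Gelfand--Graev modules}

We write $\GL_n(-q)$ for $\GU_n(q)$. Let $\bG$ be a product of general linear groups, with $G=\prod_i\GL_{n_i}(Q)$ and $p\mid Q-1$. Then $B_0(G)$ consists of the Lusztig series of the $p$-elements, and its unipotent characters form a basic set \cite{FS82}. Let $\Gamma_G$ be the component in $B_0(G)$ of the Gelfand--Graev module $\cO Ge_\psi$. Here $\psi$ is a regular character of $V$, for an $F$-stable maximal unipotent subgroup $\bV$. The module $\Gamma_G$ is indecomposable. We take $\psi$ to be $R$-invariant, so that $\Gamma_G$ is a $p$-permutation module for $GR$.

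For tori, the first assertion below goes back to Dudas \cite{Du09}.

\begin{prop}\label{GG}
We have ${}^*\cR_v\Gamma_G\cong\Gamma_L[d_v]$. If $R$ fixes $v$, the isomorphism can be chosen $R$-equivariant.
\end{prop}
\begin{proof}
The map $\iota\colon Y_v\to\hat\bG/\hat\bP$ is quasi-finite. It is affine because $\hat\bP\hat F(\hat\bP)$ is an affine variety. So $\cG[d_v]$ is perverse for $\cG=\iota_!k$ and for $\cG=R\iota_*k$. On $\hat\bG$, the complex $\cG$ becomes the pull-back under the Lang map of a complex $\cK$ that is equivariant for left translation by $\hat\bU$.

Up to a shift, the Schubert cell $\hat\bV x\hat\bP/\hat\bP$ contributes
$$R\Gamma_c\bigl(\hat\bV,\ h\mapsto\mathcal L_\psi(h)\otimes\cK(x^{-1}h\hat F(x))\bigr)$$
to $e_\psi R\Gamma(\cG)$. The Artin--Schreier system $\mathcal L_\psi$ is multiplicative and is non-trivial on each simple root subgroup. Unless the cell is open, ${}^x\hat\bU$ contains such a subgroup, and the contribution vanishes. The open cell is affine. By Artin's vanishing theorem, $e_\psi R\Gamma_c(Y_v,k)$ and $e_\psi R\Gamma(Y_v,k)$ therefore lie in degrees $\ge d_v$. By Poincar\'e duality both lie in degree $d_v$.

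Thus ${}^*\cR_v\Gamma_G[-d_v]$ is a projective module. It has the character of $\Gamma_L$, since class functions on $L$ are uniform and a Gelfand--Graev character has scalar product $\varepsilon_{\bG}\varepsilon_{\mathbf T}$ with every $R_{\mathbf T}^{\bG}(\vartheta)$.

For the second assertion, represent $e_\psi R\Gamma_c(Y_v)$ by a complex of $p$-permutation modules for $LR$. Its Brauer constructions are computed on fixed points \cite{Ri94}. A $p$-subgroup with fixed points meets $L$ trivially, so by Lang's theorem it is conjugate to some $R_1\le R$. The $R_1$-fixed points form the variety $Y_v$ of $\bG^{R_1}$, and $\psi$ restricts to a regular character. So the Brauer construction at $R_1$ has cohomology only in degree $d_v/|R_1|$, and this cohomology is a Gelfand--Graev module.

Now tensor with the reduced chain complex of the representation sphere of $d_v/|R|$ copies of the reduced regular real representation of $R$. As $|R|$ is odd, this only shifts the cohomology. It moves the cohomology of all Brauer constructions into one and the same degree. Such a complex is homotopy equivalent to a shifted $p$-permutation module \cite{Bo98}. Hence our two extensions of $\Gamma_L$ to $LR$ are indecomposable $p$-permutation modules with vertex $R$ and the same Brauer construction at $R$. They are isomorphic.
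\end{proof}

\subsection{The linear and unitary groups}

\begin{notn}\label{tower}
(i) Let $\bH_n=\GL_n^e$. An endomorphism is \emph{standard} if it is composed of a permutation of the factors, transpose-inverse on some factors, and raising all matrix entries to a power of $r$. It is then defined for all $n$ at once. Let $F$ be standard and transitive on the factors, possibly of the form in Notation~\ref{setup}(iv). Then $H_n=\GL_n(Q)$ with $Q=\pm q^e$. Assume that the $p$-part of $Q-1$ is $p^a>1$. Take $\alpha=2\pi/d$, where $d$ is the order of $q$ modulo $p$. The eigenvectors of the diagonal torus form a space $\mathbb C^n$.

(ii) Define $X*Y=\cR_v(X\boxtimes Y)$, where $v$ has two blocks of equal real coordinates, in decreasing order. By Lemma~\ref{paths}, configurations of points in $\mathbb C$ give local systems of functors, compatible with inserting small configurations into points. Permutation matrices make them equivariant for relabelling the points. So $\bigoplus_nD^b(\cO H_n)$ is a braided monoidal category: paths of real configurations give the associator, and the half turn gives the braiding $\beta$.

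(iii) The group $R$ preserves this structure. Any standard $\sigma$ commuting with $F$ and $R$ multiplies $\mathbb C^n$ by a scalar. A path from this scalar to $1$ makes $\sigma$ a braided monoidal autoequivalence. On $O_p(H_1)\cong\Za$ it acts by some $\bar\sigma\in(\Za)^\times$.

(iv) Put $\delta_n=en(n-1)/d$ and $\Gamma_n=\Gamma_{H_n}[-\delta_n]$. For a composition $\lambda$ of $n$ put $\Gamma_\lambda=\Gamma_{\lambda_1}*\Gamma_{\lambda_2}*\cdots$. Let $\cW_n$ be the category of sums of summands of the $\Gamma_\lambda$, and let $\cW=\bigoplus_n\cW_n$.

(v) Let $\Sigma_n$ be the set of multisets of $n$ roots of unity of $p$-power order that are stable under $z\mapsto z^{1+p^a}$. It labels the Lusztig series in $B_0(H_n)$. By \cite{LS23}, $\End(\Gamma_n)$ is the local ring $\Lambda_n$ of functions on $\Sigma_n$ given by symmetric polynomials over $\cO$. Put $\Lambda_\lambda=\bigotimes_i\Lambda_{\lambda_i}$. Through $\Lambda_n\to\Lambda_\lambda$, the ring $\Lambda_n$ acts on all objects of $\cW_n$. The group $O_p(Z(H_n))$ acts by the powers of the product of the $n$ roots.

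(vi) Fix a prime $r_0$ that is a primitive root modulo $p^2$, and put $Q^\circ=r_0^{(p-1)p^{a-1}}$ and $H_n^\circ=\GL_n(Q^\circ)$. The field automorphisms of $H_n^\circ$ form the group $(\Za)^\times$. Define $\cW^\circ$ in the same way, using Harish-Chandra induction, $\delta_n=0$, and the braiding of \cite{JS95}. The latter is invertible over $\cO$ by \cite{HoLe}. Since the Kostka matrix is invertible and the unipotent characters form a basic set, $\cW_n^\circ$ consists of all projective $B_0(H_n^\circ)$-modules.
\end{notn}

Write $\cW_{\bar K}$ for the idempotent completion of $\cW$ over an algebraic closure of $K$. There $\Gamma_n$ is the sum of simple objects $\Gamma(u)$, $u\in\Sigma_n$. A \emph{colour} is a multiset $t$ consisting of a single orbit. Put $X_t=\Gamma(t)$ and $z_t=Q^{-|t|}$, and write $u=\sum_tu_tt$. On endomorphisms in degree $n$ put
$$\tau=(-1)^{\delta_n}\operatorname{sgn}(Q)^n\,|H_n|_{r'}^{-1}\Tr .$$

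\begin{lem}\label{axioms}
The following hold for $\cW$, and for $\cW^\circ$ with $Q^\circ$ in place of $Q$.

{\rm (a)} The complex $\RHom(\Gamma_\lambda,\Gamma_\mu)$ lies in degree $0$. It is filtered by the $\Lambda_\nu$, for the matrices $\nu$ over $\mathbb N$ with row sums $\lambda$ and column sums $\mu$. The adjoints of $*$ preserve $\cW$.

{\rm (b)} The $\Lambda_\lambda$-modules $\Hom(\Gamma_n,\Gamma_\lambda)$ and $\Hom(\Gamma_\lambda,\Gamma_n)$ are free of rank one, with $R$-invariant generators. Composites of generators along refinements are generators.

{\rm (c)} The form $\tau$ is symmetrizing, and $X\mapsto\tau(1_X)$ is multiplicative. Its value on $\Gamma(u)$ is $\prod_th_{u_t}(z_t,z_t^2,\dots)$, where $h_i(z,z^2,\dots)=z^i/\prod_{j\le i}(1-z^j)$ is the principal specialization of the complete symmetric function.

{\rm (d)} The object $X_t*X_t$ is the sum of $\Gamma(2t)$ and one other simple object. The eigenvalue of $\beta$ on the latter is $-Q^{|t|}$ times its eigenvalue on the former.
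\end{lem}
\begin{proof}
Parts (a) and (b) follow from Theorem~\ref{mackey} and Proposition~\ref{GG}, or from their Harish-Chandra versions. The Mackey filtrations of restrictions split because $\operatorname{Ext}^1$ vanishes. Generators correspond by adjunction to the isomorphisms of Proposition~\ref{GG}.

Part (c) follows from the duality used in Lemma~\ref{generate}, the degree formula for Lusztig induction, and the degree $|H_n:C|_{r'}|C|_r$ of the regular character with centralizer $C=\prod_t\GL_{u_t}(Q^{|t|})$.

In (d) the endomorphism algebra has dimension $2$ by the Mackey formula. By (c), the values of $\tau$ on the two summands have ratio $1:z_t$. So it suffices to show that $\tau(\beta)=0$. For $\cW^\circ$ this holds because $\beta$ is supported on a non-trivial double coset. For $\cW$ choose angles stable under adding $\pi$. Then $\beta$ shifts the angles by $\pi$ and multiplies by a permutation matrix. It covers an endomorphism of $\hat\bH_n/\hat\bP$ with square $F^d$, hence with nilpotent differential. The local terms of the Lefschetz formula are therefore the naive ones \cite{Va}. There are no fixed points on $X_v$, because the parabolic subgroups at $\theta$ and $\theta+\pi$ are opposite. Thus $\beta l$ has trace $0$ on $R\Gamma_c(Y_v)$ for every $l\in L$.
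\end{proof}

\begin{lem}\label{gens}
The morphisms between the objects $\Gamma_\lambda$ of $\cW^\circ$ are generated, under sums, composition and $*$, by the $\Lambda_n$ and the morphisms between $\Gamma_{i+j}$ and $\Gamma_i*\Gamma_j$.
\end{lem}
\begin{proof}
The Harish-Chandra Mackey formula decomposes $\Hom(\Gamma_\lambda,\Gamma_\mu)$ into a direct sum over the matrices $\nu$. An element of the summand $\nu$ splits $\Gamma_\lambda$ along the rows, applies an element of $\Lambda_\nu$, reorders the entries by braidings, and merges along the columns. So we need only generate the braidings $\beta$ of $\Gamma_i*\Gamma_j$. We use induction on $n=i+j$. The summands with at least three non-zero entries span an ideal $I$, whose elements are generated by induction.

Let $LU$ be the parabolic subgroup of type $(i,j)$, and choose $V\ge U^-$. Right multiplication by $e_Ue_\psi e_U$ is an endomorphism $y$ of $\Gamma_i*\Gamma_j$ that factors through $\Gamma_n$. Its component on the trivial double coset is $|U|^{-1}$. If $i\ne j$, then $\beta y\equiv|U|^{-1}\beta$ modulo $I$. If $i=j$, then $y\beta^{-1}\equiv|U|^{-1}\beta^{-1}$ modulo $I+\Lambda_{(i,i)}$, and $\beta\in\cO[\beta^{-1}]$. Both $\beta y$ and $y\beta^{-1}$ factor through $\Gamma_n$, so $\beta$ is generated.
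\end{proof}

\begin{prop}\label{typeA}
In any bounded range of degrees there are $\Lambda_n$-linear equivalences $\Psi\colon\cW_n^\circ\to\cW_n$ that preserve the $\Gamma_n$ and commute with $*$. They satisfy $\sigma\Psi\cong\Psi\bar\sigma$ for each $\sigma$ as in Notation~\ref{tower}{\rm(iii)}. The equivalences and these isomorphisms are $R$-equivariant.
\end{prop}
\begin{proof}
We change the constraints twice, keeping the categories and the functors $*$.

\emph{Step 1: changing the parameter.} An element $(\ell,f)$ of the profinite Grothendieck--Teichm\"uller group turns a braided monoidal category with profinite automorphism groups into another one. The new braiding is $\beta(\beta^2)^{(\ell-1)/2}$, and the associator is multiplied by $f(\beta_{12}^2,\beta_{23}^2)$. Every $\ell\in\hat{\mathbb Z}^\times$ occurs, since $\ell$ is the cyclotomic character on $\operatorname{Gal}(\bar{\mathbb Q}/\mathbb Q)$ \cite{Dr91,Ih94}. Both $Q$ and $Q^\circ$ generate $1+p^a\mathbb Z_p$ topologically. So we may twist $\cW$ by an element with $Q^\ell=Q^\circ$. Now the ratio in Lemma~\ref{axioms}(d) is $-(Q^\circ)^{|t|}$ in both categories. Each $\sigma$ is still monoidal.

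\emph{Step 2: normalizing the associator.} In both categories choose $R$-invariant generators $\mathsf s_{i,j}\colon\Gamma_{i+j}\to\Gamma_i*\Gamma_j$. They are coassociative up to units of $\Lambda_{(i,j,l)}$. Multiply the associators by these units. The $\mathsf s_{i,j}$ are now coassociative. The pentagon holds up to an element of some $\Lambda_\lambda$, and composing with an iterated $\mathsf s$ shows that this element is $1$.

\emph{Step 3: the comparison over $\bar K$.} For $t\ne t'$ the object $X_t*X_{t'}$ is simple. Define $b\colon X_t*X_{t'}\to X_{t'}*X_t$ by $b\,\mathsf s=\mathsf s$, taking for $b$ a multiple of $\beta$ if $t=t'$. Then $b^2=1$ for distinct colours, and $(b-1)(b+(Q^\circ)^{|t|})=0$ for equal colours.

The braid relation holds as well. For three equal colours it comes from $\beta$, as Step~2 only changed the associator by a scalar. For three distinct colours it can be checked on the image of $\mathsf s$. For two equal colours the product has two non-isomorphic simple summands, and the equal-colour $b$ acts on them by its two eigenvalues. The remaining factors on the two sides of the relation coincide.

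We thus obtain a monoidal functor to $\cW_{\bar K}$ from the semisimple category $\mathcal H$ defined by these generators and relations. The endomorphism algebras of words in $\mathcal H$ are tensor products of Hecke algebras of type $A$. Its Grothendieck ring is a tensor product, over the colours, of rings of symmetric functions.

Fix $t$, and let $[\mu]$ be the image of the simple object labelled by the partition $\mu$. We claim that $[i]=\Gamma(it)$. This is clear for $i\le2$. By induction and the Mackey formula, $[i-1]*X_t=[i]\oplus[i-1,1]$ has exactly two simple summands. Moreover $\mathsf s$ embeds $\Gamma(it)$ in $[i]$. If $[i-1,1]=0$, then Pieri's rule gives $[i,1]=[i-1,1,1]=0$, so $[i-1]*[1,1]=0$. This contradicts the multiplicativity of $\tau$, and the claim follows.

By Lemma~\ref{axioms}(c), the value of $\tau$ on $[\mu]$ is therefore
\begin{equation}\label{hook}
s_\mu(z_t,z_t^2,\dots)=z_t^{\sum_ii\mu_i}\Big/\prod_h(1-z_t^h),
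\end{equation}
where $h$ runs over the hook lengths. This is non-zero, so our functor is faithful. It is full by the Mackey formula and a dimension count. The iterated $\mathsf s$ identifies $\Gamma(u)$ with the $b$-fixed part of the sum of all words of content $u$, and turns the $\mathsf s_{i,j}$ into inclusions. The same applies to $\cW^\circ$. We obtain a monoidal equivalence $\Psi\colon\cW^\circ_{\bar K}\to\cW_{\bar K}$ preserving $\Gamma_n$, $\Lambda_n$ and $\mathsf s$.

\emph{Step 4: integrality.} By Lemma~\ref{axioms}(b),(c), a morphism $g\colon\Gamma_i*\Gamma_j\to\Gamma_{i+j}$ over $K$ is integral if and only if $g\Lambda_{(i,j)}\mathsf s_{i,j}\subseteq\Lambda_{i+j}$. So $\Psi(\cW^\circ)\subseteq\cW$ by Lemma~\ref{gens}. The two orders $\End(\bigoplus_\lambda\Gamma_\lambda)$ are self-dual for their respective forms $\tau$. The coefficients of these forms are products of the numbers \eqref{hook}, whose valuations are the same for $Q$ and $Q^\circ$. So the orders have the same discriminant, and they are equal.

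\emph{Step 5: automorphisms.} A morphism $g$ as above is determined by the products $gf\mathsf s_{i,j}$ with $f\in\Lambda_{(i,j)}$. Hence a monoidal autoequivalence fixing the $\Gamma_n$ and $\mathsf s_{i,j}$ is determined by its action on the $\Lambda_n$. This shows that $\Psi$ is $R$-equivariant. For $\sigma$ choose $R$-invariant isomorphisms $\sigma\Gamma_n\cong\Gamma_n$. Rescale its monoidal constraints by units of the $\Lambda_{(i,j)}$ so that it fixes $\mathsf s$. As in Step~2, it is then monoidal for the new associator. It acts on $\Lambda_n$ as $\bar\sigma$ does, which completes the proof.
\end{proof}

\begin{cor}\label{Bperfect}
Let $B=B_0(H_n^\circ)$, and let $\cR\colon D^b(\cO H_n)\to D^b(\cO G)$ be given by a complex that is perfect on both sides. If $T=\cR\Psi(B)$ is rigid, then it is perfect over $B$. In particular, $\bigoplus_\lambda\Gamma_\lambda$ is a tilting complex for $B_0(H_n)$.
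\end{cor}
\begin{proof}
Let $LU\le H_n^\circ$ be the parabolic subgroup of type $\lambda$. Then $Te_U$ is obtained from a perfect complex for $\prod_iH_{\lambda_i}$ by applying $*$ and $\cR$. By $\Lambda_\lambda$-linearity, $O_p(Z(L))$ acts on it as $\prod_iO_p(Z(H_{\lambda_i}))$ does. So $Te_U$ is perfect over this group. Apply Lemmas~\ref{perfect} and~\ref{generate}.
\end{proof}

\subsection{The endomorphism algebras}

\begin{notn}\label{rig}
Let $P$ be an abelian $p$-group, and let $W=W_0\rtimes W_1\le\Aut(P)$ with $W_0$ a $p'$-group. We consider two cases.

(i) The group $W_1=R$ is a $p$-group centralizing $W_0$. Put $B=\cO[P\rtimes R]$ and $\epsilon=1$. For $x\in W_0$ let $\cM_x$ be the bimodule $B$ twisted by $x$.

(ii) The group $P=(\Za)^w$ is the $p$-part of the diagonal torus of $H_w^\circ$. We have $W_1=\fS_w\times R$ for a $p$-group $R$ of scalars, and $W_0$ is diagonal. Put $B=B_0(H_w^\circ\rtimes R)$. Let $\epsilon\in B$ be the idempotent of the largest normal $p'$-subgroup of the standard Borel subgroup. For $x\in W_0$ let $L_xU_x$ be a parabolic subgroup whose Levi factor has Weyl group $C_{\fS_w}(x)$. The coordinates of $x$ define field automorphisms of the factors of $L_x$. Put $\cM_x=Be_{U_x}\otimes_{\cO[L_xR]}e_{U_x}B$, twisted by this automorphism.

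In both cases $\cM_x$ depends only on the $W_1$-class of $x$, by \cite{HoLe}. It is a $p$-permutation bimodule, projective on both sides, with dual $\cM_{x^{-1}}$.
\end{notn}

\begin{prop}\label{unique}
Let $B\to E$ be a homomorphism to a symmetric $\cO$-order. Suppose that $\epsilon E\epsilon$ has a homomorphism onto $k$, and that $E$ has a $B$-bimodule filtration with layers $\cM_x$, one for each $W_1$-class in $W_0$.

{\rm (a)} The algebra $E$ is indecomposable, and every object of $D^b(E)$ that is perfect over $B$ is perfect.

{\rm (b)} Any two such algebras $E,E'$ are isomorphic. If they and their filtrations are graded by a quotient of $W$, inducing the natural gradings of $B$ and the $\cM_x$, then the isomorphism can be chosen graded.
\end{prop}
\begin{proof}
The group $\operatorname{Ext}^1$ vanishes between $p$-permutation lattices, so $E\cong\bigoplus_x\cM_x\cong E'$ as bimodules.

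Consider the $B$-bimodules $\cM$ that are projective on the right, and for which $\cM\epsilon$ is a summand of a sum of twists by $W$ of the $(B,\cO P)$-bimodule $B\epsilon$. This class is closed under tensor products and summands. It contains the $\cM_x$ by the Harish-Chandra Mackey formula. For such $\cM$, the bimodule $\epsilon\cM\epsilon$ is a sum of twists $\cO P_y$, $y\in W$. A homomorphism $\cO P_y\to\cO P_{y'}$ with $y\ne y'$ is not surjective. So
$$\Phi(\cM)=k\otimes_{\cO P}\epsilon\cM\epsilon$$
is naturally $W$-graded. We have $\Phi(B)=kW_1$, since $Q^\circ\equiv1\pmod p$. Also $\Phi(\cM\otimes_B\cM')=\Phi(\cM)\otimes_{kW_1}\Phi(\cM')$. The space $\Phi(\cM_x)$ is one-dimensional in each degree of $W_1xW_1$, and is zero in the other degrees.

If $\Phi(\cM)=0$, then the exact functor $\cM\otimes_B-$ kills $B\epsilon$. Every simple $B$-module is a composition factor of $B\epsilon$; in case (ii) this is the basic set property. So $\cM=0$. By Fitting's lemma, an endomorphism $f$ of $\cM$ is therefore invertible as soon as $\Phi(f)$ is.

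The algebra $\Phi(E)$ has one-dimensional homogeneous components, and we claim that they contain units. Let $u$ generate a summand $\cO P_y$ of $\epsilon E\epsilon$. The symmetrizing forms give a bimodule map $\pi\colon\epsilon E\epsilon\to\cO P$. The retraction onto $\cO P_y$ has the form $z\mapsto\pi(zu')$, where $u'$ is twisted by $y^{-1}$. Then $\pi(uu')=1$, so $uu'$ is non-zero in $\Phi(E)_1$.

The homomorphism onto $k$ now identifies $\Phi(E)$ with $kW$. After twisting by a linear character of $W/W_0$, the identification is the identity on $kW_1$. We treat $E'$ in the same way. A central idempotent of $E$ has image in $\Phi(E)_1=k$, so $E$ is indecomposable.

Consider the unit of adjunction $B\to\cM_x\otimes_B\cM_{x^{-1}}$. Its image under $\Phi$ is non-zero by the triangle identity, has degree $1$, and commutes with $W_1$. So it is a non-zero multiple of $\sum y\otimes y^{-1}$, summed over the class of $x$. Hence there is an element $c\in E\otimes_BE'$, commuting with $B$, whose image in $kW\otimes_{kW_1}kW$ is
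$$|W_0|^{-1}\sum_{y\in W_0}y\otimes y^{-1}.$$
Under $\Phi$, the endomorphism $u\otimes u'\mapsto ucu'$ of $E\otimes_BE'$ becomes an idempotent with image $kW$. Lift this idempotent to an idempotent polynomial in the endomorphism. Let $\mathcal N$ be the resulting $(E,E')$-summand, and let $n$ be the component of $1\otimes1$ in it.

Define $f\colon E\to\mathcal N$ by $u\mapsto un$. Define $g\colon\mathcal N\to E\otimes_BB=E$ using the projection $E'\to\cM_1=B$. Both $\Phi(f)$ and $\Phi(g)$ are bijective. Hence $gf$ and $fg$ are invertible, and so is $f$. Thus $n$ is a basis of $\mathcal N$ over $E$, and likewise over $E'$. This gives $E\cong E'$. In the graded case $c$ and $n$ can be taken homogeneous, which proves (b).

For $E'=E$, the invertible bimodule $\mathcal N$ is a summand of $E\otimes_BE$. So $\mathcal N\otimes_EX$ is a summand of $E\otimes_BX$ for every $X$, which proves (a).
\end{proof}

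\subsection{The quasisimple groups}

\begin{notn}\label{types}
Let $N$ be an admissible quasisimple group with $O_{p'}(N)=1$, and let $D$ be a Sylow $p$-subgroup. By the classification, $N$ is of one of the following types; see \cite[Sections 2.5, 4.10, 6.1]{GLS} and \cite{BMa92,Mal07}.
\begin{itemize}
\item[(Ab)] The group $D$ is abelian.
\item[(Def)] The group $N$ is of Lie type in characteristic $p$, of Lie rank at least $2$.
\item[(Alt)] The group $N$ is alternating of degree $n$, with $w=\lfloor n/p\rfloor\ge p$.
\item[(Lin)] The group $N$ is a quotient of $\SL_n(Q)$, with $Q=\pm q\equiv1\pmod p$ and $n\ge p$.
\item[(Cl)] The group $N$ is any other classical group in characteristic $r\neq p$ with $D$ non-abelian.
\end{itemize}
We have $Z(N)=1$ except possibly in type (Lin). In the first two types put $P=D$. In the others let $P$ be the unique abelian subgroup of maximal order in $D$. Put $M_N=N_N(P)/O_{p'}(N_N(P))$ and $W_N=\Aut_N(P)$. Then $Z(M_N)=Z(N)$.

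In types (Alt) and (Cl) we have $P=(\Za)^w$ with $w\ge p$, and $M_N=P\rtimes W_N$. Here $W_N$ has index at most $2$ in $C_m\wr\fS_w$, where $1\ne m\mid p-1$. Index $2$ occurs for $n\in\{pw,pw+1\}$ in type (Alt), and with $W_N=G(m,2,w)$ for some even-dimensional orthogonal groups. The normalizer of $O^{p'}(W_N)$ in $\Aut(P)$ permutes the coordinate lines, and so equals $\tilde W=(\Za)^\times(C_m\wr\fS_w)$. The quotient $\tilde W/W_N$ is abelian.

In type (Lin), $P$ is the sum zero subgroup of $(\Za)^n$ modulo a subgroup of the diagonal $Z$, and $M_N=P\rtimes\fS_n$. Put $\tilde M=(\Za)^n\rtimes(\fS_n\times(\Za)^\times)$. Then $\Aut(M_N)=\tilde M/Z$. Indeed, $P$ is generated as a module by the cyclic $(-1)$-eigenspace of a transposition, so its endomorphisms are scalar. Moreover $H^1(\fS_n,(\Za)^n)=0$, and $H^1$ and $H^2$ vanish for trivial $p$-torsion coefficients.

By Gross's theorem \cite{Gr82}, a $p$-automorphism of $N$ centralizing $D$ is inner. This and the descriptions above show that $C_{\Aut(N)}(P)$ is always $p$-nilpotent.
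\end{notn}

We now define the equivariance needed in Section~\ref{synthesis}. Let $N,N'$ be as above; in type (Ab) we also allow $N'=M_N$. Suppose that one of $M_N,M_{N'}$ is identified with a subgroup of the other, in such a way that $P=P'$. We require the index to be $1$, except in types (Alt) and (Cl), where it may be $2$.

Let $\mathcal A$ be the group of pairs of automorphisms of $N$ and $N'$ that stabilize $P$ and agree on $M_N\cap M_{N'}$. Let $\mathcal I$ be the group of pairs in $N_N(P)\times N_{N'}(P)$ with the same image. Let $\cD$ be the quotient of $(N\times N')\rtimes\mathcal A$ in which each element of $\mathcal I$ is identified with the pair of inner automorphisms it induces. Put
$$\hat N=\ker(\cD\to\Aut(N')),\qquad\hat N'=\ker(\cD\to\Aut(N)).$$
These groups commute, and contain $N$ and $N'$ with $p'$-index. If $Z(N)=1$, then $\cD$ is simply the subgroup $(N\times N')\mathcal A$ of $\Aut(N)\times\Aut(N')$. We call $N$ and $N'$ \emph{linked} if some complex of $\cO\cD$-modules restricts to a two-sided tilting complex for $B_0(\hat N)$ and $B_0(\hat N')$.

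\begin{prop}\label{linked}
The groups $N$ and $N'$ are linked in each of the following cases.

{\rm (a)} We have $N'=N$, with the identity identification.

{\rm (b)} The group $N$ has type {\rm (Ab)} and $N'=M_N$.

{\rm (c)} Both have type {\rm (Alt)}, both have type {\rm (Cl)}, or both have type {\rm (Lin)}, with any identification.
\end{prop}
\begin{proof}
(a) Take the regular bimodule $B_0(\hat N)\cong B_0(N)$; see Lemma~\ref{AD}.

(b) Put $A=\Aut(N)$ and $W=\Aut_A(P)$. By (E1) we need a $W/W_N$-graded tilting complex for $B_0(A)$ with endomorphism algebra $B_0(N_A(P))$. Sporadic groups and $\PSL_2(p)$ have cyclic $P$ and $|A:N|\le2$; for them see \cite{Ro98} and \cite[Section 5]{Ma96}. For alternating groups this is the graded form of Brou\'e's conjecture, proved in \cite{CR08,Ma04}.

Otherwise $N$ is the derived subgroup of $G=\bG^F$, with $\bG$ adjoint. We write $\bG$ as in Notation~\ref{setup}(iv), where $\kappa$ is the $p$-part of $|A:N|$. Choose a root of unity $e^{i\alpha}$ of $p'$-order with $qe^{i\alpha}\equiv1$ modulo a prime above $p$. Let $v$ be generic in an eigenspace of maximal dimension for $\bG_1$.

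Generic Sylow theory \cite{BMa92,Mal07} gives $L=C_G(P)=P\times O_{p'}(L)$ and $N_G(\bL)=N_G(P)$, and every eigenvector of $\bL$ is central. These data have the same generic description for $F_1$ and $F_1^\kappa$, as $\kappa$ is a power of $p$. So every element of $W$ is induced by a bijective endomorphism of $\bG$ commuting with $F$ and $R$. Thus $W=W_0\times R$, with $W_0$ a $p'$-group, and $B_0(N_A(P))=\cO[P\rtimes W]$.

Put $T=\cR_v(\cO P)$. Apply Theorem~\ref{mackey} to $v$ and its images under these endomorphisms. Only elements normalizing $\bL$ occur, and the layers are the twists of $\cO P$. So $T$ is rigid. The trivial character occurs once in its cohomology, which gives a homomorphism from $\End(T)$ onto $k$. By Proposition~\ref{unique}(a), with $R=1$, and Lemma~\ref{generate}, $T$ is a tilting complex for $B_0(G)$.

By Lemma~\ref{AD}, $B_0(A)$ is a crossed product of $B_0(G)$ with $W/W_N$. The same computation shows that $B_0(A)\otimes_{B_0(G)}T$ is a tilting complex, whose endomorphism algebra satisfies the hypotheses of Proposition~\ref{unique} in case (i). So does $\cO[P\rtimes W]$, and the two graded algebras are isomorphic.

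(c) \emph{Type} (Alt). The principal blocks of $\fS_n$ and $\fS_{n'}$ have the same weight, so they are derived equivalent \cite[Theorem 7.2]{CR08}. This suffices unless $n,n'\in\{pw,pw+1\}$. In that case we use the identity, or the Chuang--Rouquier equivalence for the residue $0$. The latter is graded by the sign \cite[Section 3]{Ma04}.

\emph{Type} (Cl). Let $A,A'$ be the projections of $\cD$. They induce the same group $W=W_0\rtimes(\fS_w\times R)\le\tilde W$ on $P$. Here $W_0$ is diagonal, and $R$ is induced by field automorphisms of $p$-power order. As $\tilde W/W_N$ is abelian, the choice of coordinates does not affect $\cD$.

Write $N$ as the derived subgroup of $G/Z(G)$, with $\bG=\bG_1^{|R|}$ and $\bG_1$ general linear, symplectic or special orthogonal. Take $\alpha$ as in Notation~\ref{tower}. An eigenvector grades the natural module by complex numbers, and the non-zero degrees come in orbits under the $m$th roots of unity. Let $v$ have a single orbit, with the maximal multiplicity $w$. Then $\bL=\bH_w\times\bG_0$, where $G_0$ is a $p'$-group and $\bG_0$ has no non-zero eigenvector. Put
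$$T=\cR_v\bigl(\Psi(B_0(H_w^\circ))\boxtimes\cO\bigr).$$
The $p'$-group $Z(G)$ acts trivially on $T$.

Let $v'$ be an image of $v$ under an automorphism, lying in a common torus with $v$. The two gradings have the same part of degree zero, and their relative position is given by the multiplicities of the bigrading. Hence the double cosets in Theorem~\ref{mackey}, taken for representatives of all cosets of $W_NR$ in $W$, correspond to the $\fS_w$-classes of elements $x\in W_0$. If the coordinates of $x$ have multiplicities $w_i$, the intersection of the Levi subgroups is $\prod_i\bH_{w_i}\times\bG_0$. There is a representative that commutes with $R$ and acts on each $\bH_{w_i}$ by a standard $\sigma_i$, with $\bar\sigma_i$ the corresponding coordinate of $x$.

By Lemmas~\ref{paths}(b) and~\ref{axioms}(a), all layers of the resulting $\Hom$-complexes lie in degree $0$. Since $\Psi$ commutes with $*$, it commutes with the adjoints of $*$. So Proposition~\ref{typeA} identifies the layers, $R$-equivariantly, with those of Notation~\ref{rig}(ii). The trivial character occurs once in the cohomology of $T\epsilon$.

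By Corollary~\ref{Bperfect}, Proposition~\ref{unique}(a) and Lemma~\ref{generate}, $T$ is a tilting complex for $B_0(G)$. As in (b), it induces a graded tilting complex for $B_0(A)$, whose endomorphism algebra satisfies the hypotheses of Proposition~\ref{unique}. The same holds for $A'$, with the same $B$ and $W$. Now apply Proposition~\ref{unique}(b) and (E1).

\emph{Type} (Lin). Let $H=\GL_n(Q)$, and let $\Theta$ be its group of field and graph automorphisms. Define $H'$ and $\Theta'$ likewise. Since $\Aut(M_N)=\tilde M/Z$, we may choose coordinates in which the identification is the identity. Let $C=\Za$ be the $p$-part of the group of determinants. Let $\tilde\cD\le H\Theta\times H'\Theta'$ consist of the pairs with the same image in $C\rtimes(\Za)^\times$. Then $\cD$ is the quotient of $\tilde\cD$ by the $p'$-parts of $Z(H)$ and $Z(H')$, by the diagonal copy of $Z$, and by the $p$-part of $\ker(\SL_n(Q)\to N)$. By (E2) we may ignore the last of these.

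Let $R$ be the $p$-part of the common group of scalars. The determinant grades the varieties $Y_v$ and the modules $\Gamma_i$ by $C$, and hence grades $\cW$. An $R$-invariant generator $\mathsf s_{i,j}$ has an $R$-invariant homogeneous component that is again a generator, because sums over non-trivial $R$-orbits lie in the radical. So we may take $\mathsf s$ homogeneous. Shift the grading of each $\Gamma_\lambda$ so that the iterated $\mathsf s\colon\Gamma_n\to\Gamma_\lambda$ has degree zero. The grading of $E=\End(\bigoplus_\lambda\Gamma_\lambda)$ is then determined by that of the $\Lambda_\lambda$, which is the polynomial degree modulo $p^a$.

By Proposition~\ref{typeA}, the algebras $E$ for $H$ and $H'$ are therefore isomorphic as $C$-graded $\cO Z$-algebras with $R$-action. Corollary~\ref{Bperfect} and the construction preceding Lemma~\ref{generate} give a $C$-graded, $R$-equivariant two-sided tilting complex $X$ on which the two $Z$-actions agree. By Lemma~\ref{AD}, its degree zero part is a complex for the subgroup $\tilde\cD_1$ of pairs whose scalar lies in $R$.

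The quotient $\tilde\cD/\tilde\cD_1$ is a cyclic $p'$-group. It stabilizes the $R$-equivariant complex $X$ by Proposition~\ref{typeA}. By the argument used for $\mathsf s$, it permutes the shifts of $X$ by elements of $C^R$. By coprime action it fixes one of them. Now (E3) completes the proof.
\end{proof}

\section{Synthesis}\label{synthesis}

We first assemble the equivalences of Proposition~\ref{linked}.

\begin{prop}\label{glue}
Let $N_1,\dots,N_t$ be pairwise commuting subgroups of $G$ that are permuted by $G$. Assume that each is as in Notation~\ref{types}, or is the group $M_N$ of a group of type {\rm (Ab)}. Put $P=P_1\cdots P_t$ and $M=N_G(P)/O_{p'}(N_G(P))$, and assume that $C_G(PO_p(G))$ is $p$-nilpotent. Make the same assumptions on $G'$. If there is an isomorphism $M\cong M'$ under which $N_i$ and $N_i'$ are linked for all $i$, then $B_0(G)$ and $B_0(G')$ are derived equivalent.
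\end{prop}
\begin{proof}
Put $N=N_1\cdots N_t$, and define $N'$ likewise. Let $\Delta_M\le N_G(P)\times N_{G'}(P')$ be the fibre product over $M$, and let $\Delta=(N\times N')\Delta_M$. By the Frattini argument, $\Delta$ projects onto $G$ and $G'$. The group $G_1=\Delta\cap G$ is generated by $N$ and the preimage of $\prod_iM_{N_i}M_{N_i'}$ in $N_G(P)$. It contains $N$ with $p'$-index.

Choose a complex $X_i$ of $\cO\cD_i$-lattices, as in the definition of linked groups, for one index in each $\Delta_M$-orbit. Transport it to the other indices. Tensor induction, with the Koszul sign rule, makes $\bigotimes_iX_i$ a complex for $(\prod_iN_i\times\prod_iN_i')\rtimes\Delta_M$. The two actions of each $\mathcal I_i$ on it agree, and the $\mathcal I_i$ generate $(N\times N')\cap\Delta_M$.

The kernels of $\prod_iN_i\to N$ and $\prod_iN_i'\to N'$ both equal $Y=\ker(\prod_iZ(N_i)\to M)$. So $X=\cO\otimes^{\mathbb L}_{\cO Y}\bigotimes_iX_i$ is a complex for $\Delta$. By (E2) it is a two-sided tilting complex for the principal blocks of $(\prod_i\hat N_i)/Y$ and $(\prod_i\hat N_i')/Y$.

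The group $G_1$ acts on $X$ through a homomorphism to $(\prod_i\hat N_i)/Y$. The target is generated by the image and by the $p'$-groups of automorphisms of the $N_i$ that act trivially on $M_{N_i}$. By coprime action, these automorphisms centralize a Sylow $p$-subgroup up to inner automorphisms. So Lemma~\ref{AD} applies, and $X$ is a two-sided tilting complex for $B_0(G_1)$ and $B_0(G_1')$.

By (E1) it remains to show that only $B_0(G)$ covers $B_0(G_1)$. Every covering block has a defect group containing $P^*=PO_p(G)$. The Brauer homomorphism at $P^*$ sends the identity of $B_0(G_1)$ to the idempotent of $O_{p'}(C_G(P^*))\le G_1$. This is a block idempotent of the $p$-nilpotent group $C_G(P^*)$, so there is only one covering block. The same holds for $G'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We may assume that $O_{p'}(G)=O_{p'}(G')=1$. Let $N_1,\dots,N_t$ be the components of $G$. Let $D$ be a Sylow $p$-subgroup, put $D_i=D\cap N_i$, and let $P$ be the product of the $P_i\le D_i$. Modulo the central $p$-subgroup $Z(F^*(G))$, the group $C_G(PO_p(G))$ embeds in $\prod_iC_{\Aut(N_i)}(P_i)$. So it is $p$-nilpotent.

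\emph{Step 1: removing the components of type {\rm (Ab)}.} Let $P_0$ be the product of their Sylow subgroups $D_i$. It is abelian and strongly closed, so $N_G(P_0)$ controls fusion. Put $\bar G=N_G(P_0)/O_{p'}(N_G(P_0))$. By Propositions~\ref{linked}(a),(b) and~\ref{glue}, $B_0(G)$ and $B_0(\bar G)$ are derived equivalent. The components of $\bar G$ are the remaining $N_i$, since any further component would centralize $PO_p(G)$. We may thus assume that neither $G$ nor $G'$ has a component of type (Ab).

\emph{Step 2: matching the components.} Identify the two fusion systems, and call the result $\cF$. By \cite[Theorem A]{OR21}, for $p\ge5$ the subsystem $O^{p'}$ of the fusion system of a simple group is simple, unless the Sylow normalizer controls fusion. The latter does not happen in our remaining types. So $\cF_i=O^{p'}(\cF_{D_i}(N_i))$ is a component of $\cF$; in type (Lin) note that $Z(N_i)\le P_i=[P_i,O^{p'}(W_{N_i})]$.

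Distinct components of $\cF$ commute with each other and with $O_p(\cF)$ \cite[Chapter 9]{As11}. Any further component would therefore lie over a subgroup of $C_D(D\cap F^*(G))$. This group is abelian by Gross's theorem, which is impossible. So the $\cF_i$ are all the components of $\cF$. After renumbering we have $D_i=D_i'$ and $\cF_i=\cF_i'$.

The groups $N_i$ and $N_i'$ have the same type. Indeed, outside type (Def) the centric radical subgroup $P_i$ has an automizer with an alternating composition factor of degree at least $p$. The Borel--Tits theorem excludes this in type (Def). Type (Lin) is recognized by the simplicity of $O^{p'}(W_{N_i})$. In type (Cl) every elementary abelian $p$-subgroup of $N_i$ is conjugate into $P_i$. This fails in type (Alt), for a subgroup acting regularly on $p^2$ points. In particular $P_i=P_i'$.

\emph{Step 3: matching the normalizers.} The subgroup $P$ is normal in $D$, and $C_M(PO_p(G))$ is a $p$-group. So $M$ and $M'$ are models of the constrained fusion system $N_{\cF}(P)$. By the uniqueness of models \cite[Theorem III.5.10]{AKO}, there is an isomorphism $M\cong M'$ that is the identity on $D$. We identify the two groups by it.

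By Gross's theorem, $O_p(\cF)$ induces inner automorphisms on each $N_i$. Its image in $N_i/Z(N_i)$ is normal in the fusion system of that group, and so is trivial. The same holds for $N_i'$. Hence $M_{N_i}$ and $M_{N_i'}$ centralize $O_p(G)$ and all $P_j$ with $j\ne i$. It follows that the centralizer of $P_i$ in $M_{N_i}M_{N_i'}$ is a $p$-group. Both groups contain the normal closure of $D_i$ in $N_M(P_i)$, with $p'$-index. So any inclusion between $W_{N_i}$ and $W_{N_i'}$ gives the same inclusion between $M_{N_i}$ and $M_{N_i'}$.

In types (Alt) and (Cl) there is such an inclusion, of index at most $2$, by Notation~\ref{types}. In type (Lin) both groups are generated by the reflections that normalize $O^{p'}(W_{N_i})$, and so they are equal. In these three types $N_i$ and $N_i'$ are linked by Proposition~\ref{linked}(c).

\emph{Step 4: type {\rm (Def)}.} Here $\cF_i$ is the full fusion system of both groups \cite{OR21}, so $M_{N_i}=M_{N_i'}$. Their centric linking systems are isomorphic \cite{Ol04}. The proper parabolic subgroups containing $D_i$ are the automorphism groups of their unipotent radicals in the linking system. So the two parabolic amalgams are isomorphic. In rank at least $3$ the group is the amalgamated sum of these subgroups \cite[Chapter 13]{Ti74}. In rank $2$, the groups of types $A_2$, $B_2$, $G_2$, ${}^2A_3$, ${}^2A_4$ and ${}^3D_4$ are distinguished by $|D_i|$ and their Levi factors. Hence $N_i\cong N_i'$.

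Every fusion preserving automorphism of $D_i$ extends to $N_i$ \cite[Theorem A]{BMO19}. So we may choose the isomorphism to be the identity on $D_i$. On the Borel subgroup $M_{N_i}$ it then differs from our identification by conjugation with an element of $Z(D_i)$, which we remove. By Proposition~\ref{linked}(a), $N_i$ and $N_i'$ are linked.

Proposition~\ref{glue} now completes the proof.
\end{proof}

\section{Glossary}\label{glossary}

\noindent\textbf{The varieties} (Notation~\ref{setup}):
\begin{itemize}
\item $v$ is an eigenvector, $Y_v$ its Deligne--Lusztig variety, and $\cR_v$ the induction functor;
\item $R$ is a $p$-group of field automorphisms.
\end{itemize}

\noindent\textbf{The linear and unitary groups} (Notation~\ref{tower} and~\ref{rig}):
\begin{itemize}
\item $H_n=\GL_n(Q)$, and $p^a$ is the $p$-part of $Q-1$;
\item $\Gamma_n$ is the shifted Gelfand--Graev module in $B_0(H_n)$, with endomorphism ring $\Lambda_n$;
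\item $\cW$ is the category generated by the $\Gamma_n$ under $*$;
\item $H_n^\circ$ and $\cW^\circ$ are the reference objects, and $\Psi\colon\cW^\circ\to\cW$ is the equivalence;
\item $\cM_x$ are the layers of the endomorphism algebras.
\end{itemize}

\noindent\textbf{The local configuration} (Notation~\ref{types} and the text following it):
\begin{itemize}
\item $P$ is the distinguished subgroup of a Sylow $p$-subgroup $D$ of $N$;
\item $M_N=N_N(P)/O_{p'}(N_N(P))$ and $W_N=\Aut_N(P)$;
\item $\cD$ is the group acting on the equivalence between two linked groups.
\end{itemize}

\begin{thebibliography}{BMO19}
\bibitem[Al76]{Al76} J.~L.~Alperin, \emph{Isomorphic blocks}, J. Algebra \textbf{43} (1976).
\bibitem[As11]{As11} M.~Aschbacher, \emph{The generalized Fitting subsystem of a fusion system}, Mem. Amer. Math. Soc. \textbf{209} (2011).
\bibitem[AKO]{AKO} M.~Aschbacher, R.~Kessar and B.~Oliver, \emph{Fusion Systems in Algebra and Topology}, Cambridge University Press, 2011.
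\bibitem[BR03]{BR03} C.~Bonnaf\'e and R.~Rouquier, \emph{Cat\'egories d\'eriv\'ees et vari\'et\'es de Deligne--Lusztig}, Publ. Math. IH\'ES \textbf{97} (2003).
\bibitem[Bo98]{Bo98} S.~Bouc, \emph{R\'esolutions de foncteurs de Mackey}, Proc. Sympos. Pure Math. \textbf{63} (1998).
\bibitem[Bra03]{Bra03} T.~Braden, \emph{Hyperbolic localization of intersection cohomology}, Transform. Groups \textbf{8} (2003).
\bibitem[BMO12]{BMO12} C.~Broto, J.~M.~M\o ller and B.~Oliver, \emph{Equivalences between fusion systems of finite groups of Lie type}, J. Amer. Math. Soc. \textbf{25} (2012).
\bibitem[BMO19]{BMO19} C.~Broto, J.~M.~M\o ller and B.~Oliver, \emph{Automorphisms of fusion systems of finite simple groups of Lie type}, Mem. Amer. Math. Soc. \textbf{262} (2019).
\bibitem[Br90]{Br90} M.~Brou\'e, \emph{Isom\'etries parfaites, types de blocs, cat\'egories d\'eriv\'ees}, Ast\'erisque \textbf{181--182} (1990).
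\bibitem[BMa92]{BMa92} M.~Brou\'e and G.~Malle, \emph{Th\'eor\`emes de Sylow g\'en\'eriques pour les groupes r\'eductifs sur les corps finis}, Math. Ann. \textbf{292} (1992).
\bibitem[BMi97]{BMi97} M.~Brou\'e and J.~Michel, \emph{Sur certains \'el\'ements r\'eguliers des groupes de Weyl et les vari\'et\'es de Deligne--Lusztig associ\'ees}, Progr. Math. \textbf{141} (1997).
\bibitem[CR08]{CR08} J.~Chuang and R.~Rouquier, \emph{Derived equivalences for symmetric groups and $\mathfrak{sl}_2$-categorification}, Ann. of Math. \textbf{167} (2008).
\bibitem[Co26]{Co26} S.~Cotner, \emph{Base change and the Mackey formula in Deligne--Lusztig theory}, arXiv:2609.22331.
\bibitem[Da77]{Da77} E.~C.~Dade, \emph{Remarks on isomorphic blocks}, J. Algebra \textbf{45} (1977).
\bibitem[DM14]{DM14} F.~Digne and J.~Michel, \emph{Parabolic Deligne--Lusztig varieties}, Adv. Math. \textbf{257} (2014).
\bibitem[Dr91]{Dr91} V.~G.~Drinfeld, \emph{On quasitriangular quasi-Hopf algebras and a group closely connected with $\operatorname{Gal}(\bar{\mathbb Q}/\mathbb Q)$}, Leningrad Math. J. \textbf{2} (1991).
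\bibitem[Du09]{Du09} O.~Dudas, \emph{Deligne--Lusztig restriction of a Gelfand--Graev module}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{42} (2009).
\bibitem[DVV]{DVV} O.~Dudas, M.~Varagnolo and E.~Vasserot, \emph{Categorical actions on unipotent representations of finite classical groups}, arXiv:1603.00742.
\bibitem[Et26]{Et26} A.~Eteve, \emph{On the Brou\'e--Digne--Michel conjectures: disjointness of the cohomology groups}, arXiv:2611.16017.
\bibitem[FS82]{FS82} P.~Fong and B.~Srinivasan, \emph{The blocks of finite general linear and unitary groups}, Invent. Math. \textbf{69} (1982).
\bibitem[GRV]{GRV} D.~Gaitsgory, N.~Rozenblyum and Y.~Varshavsky, \emph{Applications of (higher) categorical trace II: Deligne--Lusztig theory}, arXiv:2603.26957.
\bibitem[GLS]{GLS} D.~Gorenstein, R.~Lyons and R.~Solomon, \emph{The Classification of the Finite Simple Groups, Number 3}, Amer. Math. Soc., 1998.
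\bibitem[Gr82]{Gr82} F.~Gross, \emph{Automorphisms which centralize a Sylow $p$-subgroup}, J. Algebra \textbf{77} (1982).
\bibitem[HL26]{HL26} G.~Hiss and C.~Lassueur, \emph{On the source algebra equivalence class of blocks with cyclic defect groups, III}, arXiv:2601.01582.
\bibitem[HoLe]{HoLe} R.~B.~Howlett and G.~I.~Lehrer, \emph{On Harish-Chandra induction and restriction for modules of Levi subgroups}, J. Algebra \textbf{165} (1994).
\bibitem[Ih94]{Ih94} Y.~Ihara, \emph{On the embedding of $\operatorname{Gal}(\bar{\mathbb Q}/\mathbb Q)$ into $\widehat{GT}$}, London Math. Soc. Lecture Note Ser. \textbf{200} (1994).
\bibitem[JS95]{JS95} A.~Joyal and R.~Street, \emph{The category of representations of the general linear groups over a finite field}, J. Algebra \textbf{176} (1995).
\bibitem[KW93]{KW93} D.~Kazhdan and H.~Wenzl, \emph{Reconstructing monoidal categories}, Adv. Soviet Math. \textbf{16} (1993).
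\bibitem[Ke00]{Ke00} B.~Keller, \emph{Bimodule complexes via strong homotopy actions}, Algebr. Represent. Theory \textbf{3} (2000).
\bibitem[LS23]{LS23} T.-J.~Li and J.~Shotton, \emph{On endomorphism algebras of Gelfand--Graev representations II}, Bull. London Math. Soc. \textbf{55} (2023).
\bibitem[Li14]{Li14} M.~Livesey, \emph{A note on perfect isometries between finite general linear and unitary groups at unitary primes}, arXiv:1411.6862.
\bibitem[Mal07]{Mal07} G.~Malle, \emph{Height $0$ characters of finite groups of Lie type}, Represent. Theory \textbf{11} (2007).
\bibitem[Ma96]{Ma96} A.~Marcus, \emph{On equivalences between blocks of group algebras: reduction to the simple components}, J. Algebra \textbf{184} (1996).
\bibitem[Ma03]{Ma03} A.~Marcus, \emph{Tilting complexes for group graded algebras}, J. Group Theory \textbf{6} (2003).
\bibitem[Ma04]{Ma04} A.~Marcus, \emph{Brou\'e's abelian defect group conjecture for alternating groups}, Proc. Amer. Math. Soc. \textbf{132} (2004).
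\bibitem[Ol04]{Ol04} B.~Oliver, \emph{Equivalences of classifying spaces completed at odd primes}, Math. Proc. Cambridge Philos. Soc. \textbf{137} (2004).
\bibitem[OR21]{OR21} B.~Oliver and A.~Ruiz, \emph{Simplicity of fusion systems of finite simple groups}, Trans. Amer. Math. Soc. \textbf{374} (2021).
\bibitem[Pu90]{Pu90} L.~Puig, \emph{Alg\`ebres de source de certains blocs des groupes de Chevalley}, Ast\'erisque \textbf{181--182} (1990).
\bibitem[Rz19]{Rz19} T.~Richarz, \emph{Spaces with $\mathbb G_m$-action, hyperbolic localization and nearby cycles}, J. Algebraic Geom. \textbf{28} (2019).
\bibitem[Ri89]{Ri89} J.~Rickard, \emph{Derived categories and stable equivalence}, J. Pure Appl. Algebra \textbf{61} (1989).
\bibitem[Ri94]{Ri94} J.~Rickard, \emph{Finite group actions and \'etale cohomology}, Publ. Math. IH\'ES \textbf{80} (1994).
\bibitem[Rob00]{Rob00} G.~R.~Robinson, \emph{A note on perfect isometries}, J. Algebra \textbf{226} (2000).
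\bibitem[Ro98]{Ro98} R.~Rouquier, \emph{The derived category of blocks with cyclic defect groups}, Lecture Notes in Math. \textbf{1685} (1998).
\bibitem[Ro01]{Ro01} R.~Rouquier, \emph{Block theory via stable and Rickard equivalences}, in: Modular Representation Theory of Finite Groups, de Gruyter, 2001.
\bibitem[Ti74]{Ti74} J.~Tits, \emph{Buildings of Spherical Type and Finite BN-Pairs}, Lecture Notes in Math. \textbf{386} (1974).
\bibitem[Va]{Va} Y.~Varshavsky, \emph{Local terms for transversal intersections}, arXiv:2003.06815.
\end{thebibliography}
\end{document}
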